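\documentclass[12pt]{amsart}

\usepackage{amssymb,geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Au}{\mathbb{A}^1}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
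\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}

\title{Orders of torsion cycles on quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Chow groups of smooth projective quadrics contain torsion elements of arbitrarily large order. The largest possible order grows exponentially with the dimension when the dimension is even, and is at most $2$ when it is odd. In the graded Grothendieck group the Adams operations force the orders to grow at most linearly, and we prove that the resulting bound is optimal up to a factor $2$. We also construct a quadric of dimension $12$ whose Chow group of codimension $4$ has torsion subgroup $\Z/4\Z$. No element of order $4$ exists in smaller codimension.
\end{abstract}

\maketitle

\section{Introduction}

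Our aim is to find out how large the order of a torsion element in the Chow group of a quadric can be.

Let $Q$ be a smooth projective quadric of dimension $D$ over a field of characteristic not $2$. Write $\CH^j(Q)$ for its Chow group of codimension $j$ cycles, and $K_0(Q)^{(j)}$ for the subgroup of $K_0(Q)$ generated by the coherent sheaves with support of codimension at least $j$. Sending a subvariety to its structure sheaf defines a surjection
\[
\varphi^j\colon \CH^j(Q)\to K_0(Q)^{(j/j+1)}:=K_0(Q)^{(j)}/K_0(Q)^{(j+1)}
\]
with torsion kernel. The group $K_0(Q)$ was computed by Swan \cite{Swan}, and is torsion-free. The source and the target of $\varphi^j$ may have $2$-primary torsion, and describing it is an old problem (see the introduction of \cite{Kar96}).

Karpenko proved that $\Tors\CH^j(Q)$ has at most two elements for $j\leq 3$ (see \cite{Kar90, Kar91}, and \cite{HLS} for characteristic $2$), and at most four elements for $j=4$ and $D>6$ (see \cite{Kar96}). For excellent quadrics the torsion was computed by Rost \cite{Rost90}, and is killed by $2$. Karpenko and Merkurjev \cite{KM} found quadrics for which it is infinite. Further bounds and references can be found in \cite[\S 8]{SS}. These results leave open whether the torsion always has exponent $2$, or at least bounded exponent. To our knowledge no torsion element of order greater than $2$ was known. We answer both questions in the negative, and determine the rate of growth of the exponent.

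Section \ref{upper} contains the upper bounds. Those for the Chow groups are elementary. For the graded Grothendieck group we compare the eigenvalues of an Adams operation, and find that the torsion of $K_0(Q)^{(j/j+1)}$ is killed by $2$, unless $n=D/2-j$ is a positive even integer, in which case it is killed by $2^{v_2(n)+2}$ (Theorem \ref{th:adams}). In particular its exponent is at most $2D$.

In Sections \ref{conics} and \ref{sums} we show that the Chow groups behave very differently. We construct zero-cycles of large order on products of conics, and realize the group $\CH_0$ of such a product as a direct summand of the middle Chow group of a quadric. Let $e(D)$ be the largest order of a torsion element of $\CH(Q)$, where $Q$ runs over the quadrics of dimension $D$ over all extensions of a given field. We obtain (Theorem \ref{th:main})
\[
e(D)\leq 2\ \text{ for $D$ odd},\qquad
2^{\lfloor (D+2)/20\rfloor-1}\leq e(D)\leq 2^{(D+2)/2}\ \text{ for $D$ even}.
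\]
Thus for even $D$ the function $\log_2e(D)$ has the order of magnitude of $D$. We do not determine the best constants.

In Section \ref{transfers} we give a second construction, based on transfers of Pfister forms, whose torsion remains visible in $K$-theory. For every $n\geq 1$ it yields an element of order $2^{v_2(n)+1}$ in a group $K_0(Q)^{(j/j+1)}$ with $D/2-j=n$ (Theorem \ref{th:sharp}). As an application we obtain a quadric of dimension $12$ such that
\[
\Tors\CH^4(Q)\simeq\Z/4\Z,
\]
so that the bound of \cite{Kar96} is attained by a cyclic group (Corollary \ref{cor:four}).\\

All fields have characteristic different from $2$, and we fix such a field $k$. Varieties are separated and of finite type over a field, and subvarieties are closed and integral. Quadrics are smooth, projective and of positive dimension. We write $\overline X$ for the base change of $X$ to an algebraic closure, and $K_0'(X)$ for the Grothendieck group of coherent sheaves. Lower indices, as in $\CH_i(X)$ or $K_0'(X)_{(i)}$, refer to dimension. The projective bundle $\Pp(E)$ parametrizes lines in $E$, and $v_2$ is the $2$-adic valuation.

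\section{Upper bounds}\label{upper}

\subsection{Chow groups}
Let $Q\subset\Pp(V)$ be the quadric of dimension $D$ given by a quadratic form $q$ over a field $F$, and $h\in\CH^1(Q)$ the hyperplane class. We recall some facts from \cite[\S 68]{EKM}. The Chow group of a split quadric is torsion-free, so that $\Tors\CH(Q)$ is the kernel of $\CH(Q)\to\CH(\overline Q)$. For $j<D/2$ we have $\CH^j(\overline Q)=\Z h^j$, hence
\begin{equation}\label{eq:low}
\CH^j(Q)=\Z h^j\oplus\Tors\CH^j(Q)\quad\text{for } j<D/2.
\end{equation}
If $D$ is odd, then $1,h,\dots,h^D$ is a basis of $\CH(\overline Q)_\Q$, and we set $\zeta=0$. If $D=2d$, a basis is obtained by adding the element
\[
\zeta=l-l'\in\CH^d(\overline Q),
\]
where $l,l'$ are the classes of the two families of $d$-dimensional linear subspaces of $\overline Q$. In this case
\begin{equation}\label{eq:zeta}
h\zeta=0\quad\text{and}\quad \deg(\zeta l)=-\deg(\zeta l')=\pm1.
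\end{equation}
Finally, if $q$ is the orthogonal sum of a hyperbolic plane and of a form with quadric $Q'$, then Rost's decomposition \cite[\S 70]{EKM} yields
\begin{equation}\label{eq:rost}
\Tors\CH^{j+1}(Q)\simeq\Tors\CH^j(Q').
\end{equation}

The next statement is elementary, and presumably known.

\begin{proposition}\label{prop:easy}
The torsion subgroups of $\CH^j(Q)$ and $K_0(Q)^{(j/j+1)}$ are killed by $2^{\lfloor (D+2)/2\rfloor}$. If $D$ is odd, then $\Tors\CH(Q)$ is killed by $2$.
\end{proposition}
\begin{proof}
The form $q$ is split by a tower of at most $\lfloor (D+2)/2\rfloor$ quadratic extensions. For a split quadric $\varphi^j$ is an isomorphism of torsion-free groups, so the first statement follows by a transfer argument.

Let $v\in V$ be an anisotropic vector and $\tau_v$ the corresponding reflection. The projection from $v$ is a flat double cover $\pi\colon Q\to\Pp^D$ with involution $\tau_v$, so that $\pi^*\circ\pi_*=1+(\tau_v)_*$. As $\CH(\Pp^D)$ is torsion-free, $\tau_v$ acts on $\Tors\CH(Q)$ by $-1$. The product of the $D+2$ reflections attached to an orthogonal basis is $-\mathrm{id}_V$, which acts trivially on $Q$. Hence $(-1)^D$ acts as the identity on $\Tors\CH(Q)$.
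\end{proof}

\subsection{The graded Grothendieck group}
Let $X$ be a smooth quasi-projective variety. The Adams operation $\psi^3$ preserves the topological filtration of $K_0(X)[1/3]$, and acts on $K_0(X)^{(j/j+1)}[1/3]$ by multiplication by $3^j$ (see \cite[\S 5]{GS}, or \cite[Proposition 5.1]{HM} for the homological version). As in \cite[\S 5.1]{HM}, we bound the order of an element by showing that it also has a second eigenvalue.

\begin{theorem}\label{th:adams}
Let $Q$ be a quadric of dimension $D$, and $j\geq0$. If $n=D/2-j$ is a positive even integer, then the torsion of $K_0(Q)^{(j/j+1)}$ is killed by $2^{v_2(n)+2}$. In all other cases it is killed by $2$.
\end{theorem}
\begin{proof}
Write $K=K_0(Q)$. By \cite{Swan} this group is torsion-free, so the Chern character embeds it into $\CH(\overline Q)_\Q$. Let $\eta=1-[\cO_Q(-1)]$ and $R=\Z[\eta]\subset K$. We have $\eta K^{(j)}\subset K^{(j+1)}$. Since $1,\eta,\dots,\eta^D$ is a basis of $R$ and $\eta^{D+1}=0$, we also have
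\begin{equation}\label{eq:R}
R\cap\eta^{j+1}R_\Q=\eta^{j+1}R\subset K^{(j+1)}.
\end{equation}

Let $x\in K^{(j)}$ be an element having a nonzero multiple in $K^{(j+1)}$. Denote by $i\colon Q\to\Pp(V)$ the immersion, and set $H=1-[\cO_{\Pp(V)}(-1)]$. The element $i_*x$ has rank zero, hence equals $H\cdot P(H)$ for a polynomial $P$ with integer coefficients. Set
\[
g=P(\eta)\in R,\qquad f=(2-\eta)^{-1}g\in R_\Q,\qquad y=x-f\in K_\Q.
\]
As $i_*1=H(2-H)$, the projection formula gives $i_*y=0$. The kernel of $i_*$ on $\CH(\overline Q)_\Q$ is $\Q\zeta$, so the Riemann--Roch theorem and the relation $h\zeta=0$ imply that $\ch(y)\in\Q\zeta$. In particular $\eta y=0$. Now $\ch(x)$ has no component of codimension $\leq j$, and $\ch(f)$ is a polynomial in $h$. It follows that $f\in\eta^{j+1}R_\Q$, and that $y=0$ unless $D=2d$ with $d>j$.

By \eqref{eq:R} we have $g\in K^{(j+1)}$, and therefore
\begin{equation}\label{eq:2f}
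2f=g+\eta f=g+\eta x\in K^{(j+1)}.
\end{equation}
If $y=0$, this shows that the class of $x$ is killed by $2$.

Assume now that $D=2d$ and $n=d-j>0$. Then $\psi^3y=3^dy$. The element
\[
u=1-\eta+\eta^2=3-(2-\eta)(1+\eta)
\]
is invertible in $R$, and we have
\[
\psi^3(2-\eta)=(2-\eta)u,\qquad \psi^3\eta-\eta=\eta(1-\eta)(2-\eta).
\]
The first formula gives $(2-\eta)\psi^3f=u^{-1}\psi^3g$, and the second one shows that $\psi^3g-g\in(2-\eta)R$. Hence
\[
3\psi^3f-f=(2-\eta)^{-1}(\psi^3g-g)+(1+\eta)u^{-1}\psi^3g\in R.
\]
This element lies in $\eta^{j+1}R_\Q$, hence in $K^{(j+1)}$ by \eqref{eq:R}. Since $3^{d+1}-1$ is even, we deduce from \eqref{eq:2f} that
\[
3\psi^3x-3^{d+1}x=(3\psi^3f-f)-(3^{d+1}-1)f\in K^{(j+1)}.
\]
Thus $\psi^3$ multiplies the class of $x$ in $K^{(j/j+1)}[1/3]$ both by $3^d$ and by $3^j$. The order of the class of $x$ in $K^{(j/j+1)}$ is a power of $2$ by Proposition \ref{prop:easy}, so it divides $3^n-1$. It remains to note that $v_2(3^n-1)$ equals $1$ for odd $n$, and $v_2(n)+2$ for even $n$.
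\end{proof}

\begin{corollary}\label{cor:linear}
Every torsion element of the graded Grothendieck group of a quadric of dimension $D$ has order at most $2D$.\qed
\end{corollary}

\begin{remark}
The torsion of $K_0(Q)^{(j/j+1)}$ was first analysed by Karpenko in \cite[\S 3]{Kar90}, where the special role of the forms of even dimension and trivial discriminant already appears. The point of Theorem \ref{th:adams} is the bound in terms of $v_2(n)$ for such forms.
\end{remark}

\section{Products of conics}\label{conics}

\subsection{Torus actions}
The proof of the next lemma is the degeneration argument of Hirschowitz \cite{Hir}.

\begin{lemma}\label{lemm:torus}
Let $T\to T'$ be a surjective homomorphism of split tori, $Y$ a variety with an action of $T$, and $\pi\colon Y\to T'$ an equivariant morphism with generic fiber $Y'$. Then the restriction $\CH_{i+\dim T'}(Y)\to\CH_i(Y')$ is an isomorphism for every $i$.
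\end{lemma}
\begin{proof}
The restriction is surjective, and its kernel is generated by the classes of the subvarieties $\Gamma\subset Y$ not dominating $T'$. Take such a subvariety and a homomorphism $\lambda\colon\Gm\to T$. Let $\widetilde\Gamma$ be the closure in $\Au\times Y$ of the set of points $(s,\lambda(s)y)$ with $s\in\Gm$ and $y\in\Gamma$. Its fiber over $1$ is $\Gamma$, so $[\Gamma]$ is rationally equivalent to the cycle of its (possibly empty) fiber $\Gamma_0$ over $0$.

The closure of the image of $\widetilde\Gamma$ in $\Au\times T'$ is irreducible, dominates $\Au$, and has dimension at most $\dim T'$. Hence no component of $\Gamma_0$ dominates $T'$. Moreover each component of $\Gamma_0$ is stable under $\lambda(\Gm)$, and under every subtorus of $T$ stabilizing $\Gamma$. Letting $\lambda$ run over a basis of the cocharacters of $T$, we find that $[\Gamma]$ is rationally equivalent to a cycle whose components are $T$-stable and do not dominate $T'$. Such a cycle is zero, because $T$ acts transitively on $T'$.
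\end{proof}

We will also use the following theorem of Fulton, MacPherson, Sottile and Sturmfels.

\begin{theorem}[{\cite[Theorem 1]{FMSS}}]\label{th:FMSS}
Let a torus $T$ act on a variety $Y$ over an algebraically closed field. Then $\CH_i(Y)$ is the quotient of the free abelian group on the $T$-stable subvarieties of dimension $i$ by the subgroup generated by the cycles $\divi(f)$, where $f$ is a nonzero rational function on a $T$-stable subvariety of dimension $i+1$ which is an eigenvector for $T$.
\end{theorem}

\subsection{Zero-cycles of large order}
Let $r\geq1$. Consider the torus $T=\Gm^r\times\Gm^r$ over $k$, and its subgroup
\[
G=G_1\times G_2=\{\pm1\}^r\times\{\pm1\}^r.
\]

\begin{dfn}
Let $a_1,\dots,a_m$ be characters of the first factor $\Gm^r$, and $b_1,\dots,b_m$ characters of the second one. We view them as characters of $T$, and call the family $(a_i,b_i)$ \emph{intersecting} if for all nontrivial elements $g_1\in G_1$ and $g_2\in G_2$ there is an index $i$ such that $a_i(g_1)=b_i(g_2)=-1$.
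\end{dfn}

The name and the following counting argument come from the theory of intersecting codes (see \cite{CL}).

\begin{lemma}\label{lemm:code}
There is an intersecting family with $m=5r$.
\end{lemma}
\begin{proof}
Choose the exponents of the monomials $a_i,b_i$ in $\{0,1\}$, uniformly and independently. For given $g_1$ and $g_2$ the condition fails with probability $(3/4)^{5r}$. There are fewer than $4^r$ pairs $(g_1,g_2)$, and $4^r(3/4)^{5r}=(243/256)^r<1$.
\end{proof}

Let us fix an intersecting family, and let $Y\subset T\times(\Pp^2)^m$ be given by the equations
\[
a_i(s)u_i^2+b_i(s)v_i^2=w_i^2\qquad(i=1,\dots,m),
\]
where $s\in T$. The torus $T$ acts on $Y$ by the formula
\[
t\cdot\big(s,(u_i:v_i:w_i)_i\big)=\big(t^2s,(a_i(t)^{-1}u_i:b_i(t)^{-1}v_i:w_i)_i\big).
\]
The generic fiber $X$ of the projection $Y\to T$ is the product of the conics of the quaternion algebras $(a_i,b_i)$ over $k(T)$. Denote by $P$ the fiber over $1$. The group $G$ acts on $P$, and we write $G_y$ for the stabilizer of a point $y\in P(\overline k)$. As in the fixed point method of \cite{RY}, our invariant will be read off from these stabilizers.

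\begin{lemma}\label{lemm:stab}
If $G_y\cap G_1\neq1$, then $G_y\subset G_1$.
\end{lemma}
\begin{proof}
Otherwise $G_y$ contains elements $(g_1,1)$ and $(g_1',g_2)$ with $g_1\neq1$ and $g_2\neq1$. Choose $i$ such that $a_i(g_1)=b_i(g_2)=-1$. Then $(a_i,b_i)$ maps $G_y$ onto $\{\pm1\}^2$, so the $i$th coordinate of $y$ is fixed by all sign changes of $u_i$ and $v_i$. It is therefore one of the three coordinate points of $\Pp^2$. None of them lies on the conic $u_i^2+v_i^2=w_i^2$.
\end{proof}

\begin{proposition}\label{prop:conics}
The group $\CH_0(X)$ contains an element of order $2^{r-1}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemm:torus} we have $\CH_0(X)=\CH_{2r}(Y)$. Let $y_1$ (resp.\ $y_2$) be the point of $P$ all of whose coordinates are $(0:1:1)$ (resp.\ $(1:0:1)$). The group $G_1$ fixes $y_1$ and $G_2$ fixes $y_2$. By Lemma \ref{lemm:stab} these are the full stabilizers. Thus the orbits $Ty_1$ and $Ty_2$ are subvarieties of $Y$, finite of degree $2^r$ over $T$. The element
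\[
z=[Ty_1]-[Ty_2]\in\CH_{2r}(Y)=\CH_0(X)
\]
has degree zero. It is a torsion element, since $\overline X\simeq(\Pp^1)^m$. It will suffice to prove that its order is divisible by $2^{r-1}$, and for this we may assume that $k$ is algebraically closed.

The action morphism $\mu\colon T\times P\to Y$ is an \'etale $G$-torsor. If $\alpha$ is a combination of $T$-stable subvarieties of dimension $2r$, then $\mu^*\alpha=T\times\alpha_0$ for a zero-cycle $\alpha_0=\sum n_y[y]$ on $P$. We set
\[
\nu(\alpha)=\sum_{G_y\subset G_1}n_y\in\Z.
\]
Then $\nu([Ty_1])=2^r$ and $\nu([Ty_2])=0$. We claim that $\nu$ induces a homomorphism $\CH_{2r}(Y)\to\Z/2^{2r-1}\Z$. The image of $z$ will then have order $2^{r-1}$, as required.

By Theorem \ref{th:FMSS} we have to consider $\alpha=\divi(f)$, where $f$ is an eigenfunction on a $T$-stable subvariety $W$ of dimension $2r+1$. We have $\mu^{-1}W=T\times\Gamma$, where $\Gamma\subset P$ is a reduced projective curve whose components are permuted transitively by $G$. The function $\mu^*f$ is the product of a character of $T$ and of a rational function $f_0$ on $\Gamma$, and $\alpha_0=\divi(f_0)$. As $\mu^*f$ is $G$-invariant, each element of $G$ multiplies $f_0$ by a sign.

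Assume first that some element $g\neq1$ of $G$ acts trivially on $\Gamma$. If $g\notin G_1$, then no point of $\Gamma$ contributes to $\nu(\alpha)$. If $g\in G_1$, then all points contribute by Lemma \ref{lemm:stab}, so that $\nu(\alpha)=\deg\divi(f_0)$. In both cases $\nu(\alpha)=0$.

Assume now that $G$ acts faithfully on $\Gamma$, and let $\Gamma'$ be the normalization of $\Gamma$. Since $G$ is abelian and transitive on the components, the stabilizer of a point of $\Gamma'$ acts faithfully on the component through that point. Its order being invertible in $k$, it acts faithfully on the tangent line, hence has order at most $2$. So the cardinality of each $G$-orbit in $\Gamma'$ is divisible by $2^{2r-1}$. The integer $\nu(\alpha)$ is the sum of the orders of $f_0$ at the points of a $G$-stable subset of $\Gamma'$, and these orders are constant on orbits. The claim follows.
\end{proof}

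\section{Sums of norm forms}\label{sums}

\subsection{A direct summand of the middle Chow group}
Let $A_1,\dots,A_m$ be quaternion algebras over a field $F$, with $m\geq2$. Let $q_i$ be the reduced norm form of $A_i$, and $X_i$ the conic of $2$-dimensional right ideals of $A_i$. Denote by $\cI_i\subset A_i\otimes\cO_{X_i}$ the tautological bundle, of rank $2$. We set
\[
X=X_1\times\dots\times X_m,\qquad E=\cI_1\times\dots\times\cI_m,
\]
so that $E$ is a vector bundle of rank $2m$ over $X$. Let $Q$ be the quadric of dimension $4m-2$ over $F'=F(t_2,\dots,t_m)$ given by the form
\[
q_1\perp t_2q_2\perp\dots\perp t_mq_m.
\]
This form vanishes on $E$. The morphisms $X\leftarrow\Pp(E)_{F'}\to Q$ therefore induce, by pull-back and push-forward, a homomorphism
\[
\iota\colon\CH_0(X)\to\CH_{2m-1}(Q).
\]

Let $U_i$ be the complement of the origin in the affine space $A_i$, and $Z_i\subset U_i$ the hypersurface $q_i=0$. Set $U=\prod U_i$ and $Z=\prod Z_i$. A nonzero quaternion of norm zero lies in exactly one $2$-dimensional right ideal, namely the one it generates. This identifies $Z_i$ with the complement of the zero-section in $\cI_i$, and $Z$ with an open subscheme of $E$.

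\begin{lemma}\label{lemm:Z}
The pull-back $\CH_0(X)\to\CH_{2m}(Z)$ is an isomorphism, and $\CH_s(Z)=0$ for $s<2m$.
\end{lemma}
\begin{proof}
The group $\CH_s(Z)$ is a quotient of $\CH_s(E)=\CH_{s-2m}(X)$. The complement of $Z$ in $E$ is the union of the kernels of the projections $E\to\cI_i$. The cycles on the $i$th kernel correspond to multiples of $c_2(\cI_i)$ in $\CH(X)$. This class vanishes, because $\cI_i$ comes from a curve.
\end{proof}

The construction of the homomorphism $\rho$ in the next proof is the usual Cayley trick (see for instance \cite{Jiang}). The point is that it descends to the generic member of the linear system.

\begin{proposition}\label{prop:summand}
The homomorphism $\iota$ is a split injection.
\end{proposition}
\begin{proof}
Let $\cC\subset\Pp^{m-1}\times U$ be the hypersurface $t_1q_1+\dots+t_mq_m=0$. It is smooth, since the differential of $q_i$ does not vanish on $U_i$. It contains the smooth subvariety $\Pp^{m-1}\times Z$, of codimension $m-1$. Let $j\colon\Pp^{m-1}\times Z\to\cC$ be the immersion and $p\colon\Pp^{m-1}\times Z\to Z$ the projection, and set
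\[
\rho=p_*\circ j^*\colon\CH_{s+m-1}(\cC)\to\CH_s(Z).
\]
The normal bundle of $j$ is the kernel of the surjection $\cO^m\to\cO(1)$ given by $t_1,\dots,t_m$. Its top Chern class is $(-c_1(\cO(1)))^{m-1}$, so the self-intersection formula yields
\begin{equation}\label{eq:retraction}
\rho\circ j_*\circ p^*=(-1)^{m-1}\,\mathrm{id}.
\end{equation}

We now take $s=2m$, and claim that $\rho$ vanishes on the cycles supported on the divisor $t_i=0$. Let $\cC',Z',\rho'$ be the objects attached in the same way to the $m-1$ algebras other than $A_i$. The divisor is $\cC'\times U_i$, and it meets $\Pp^{m-1}\times Z$ transversally along $\Pp^{m-2}\times Z'\times Z_i$. As $U_i$ is open in an affine space, the group $\CH(\cC'\times U_i)$ consists of the elements $\gamma\times[U_i]$ with $\gamma\in\CH(\cC')$. By transversality $\rho$ maps the push-forward of such an element to $\rho'(\gamma)\times[Z_i]$. Since $\dim Z_i=3$, we have $\rho'(\gamma)\in\CH_{2m-3}(Z')$, and this group is zero by Lemma \ref{lemm:Z}. This proves the claim.

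Let $T'\subset\Pp^{m-1}$ be the open torus and $\cC^\circ\subset\cC$ its inverse image. By the claim, $\rho$ factors through $\CH_{3m-1}(\cC^\circ)$. The torus $\Gm^m$ acts on $\cC^\circ$, an element $(\lambda_i)$ multiplying $t_i$ by $\lambda_i^2$ and the coordinate in $U_i$ by $\lambda_i^{-1}$. By Lemma \ref{lemm:torus} we obtain a homomorphism
\[
\overline\rho\colon\CH_{2m}(C)\to\CH_{2m}(Z)=\CH_0(X),
\]
where $C$ is the generic fiber of $\cC^\circ\to T'$.

The $F'$-variety $C$ is an open subscheme of the punctured affine cone over $Q$, whence a flat pull-back $\sigma\colon\CH_{2m-1}(Q)\to\CH_{2m}(C)$. Let $x$ be a closed point of $X$, and $Z_x$ the fiber of $Z$ over $x$. Then $\sigma\circ\iota[x]$ is the class of $(Z_x)_{F'}\subset C$, which is the restriction of $j_*p^*[Z_x]$ to $C$. By \eqref{eq:retraction} we have $\overline\rho\circ\sigma\circ\iota=(-1)^{m-1}\,\mathrm{id}$.
\end{proof}

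\subsection{Exponential growth}
Putting together Lemma \ref{lemm:code} and Propositions \ref{prop:conics} and \ref{prop:summand}, we get:

\begin{theorem}\label{th:exponential}
For every $r\geq1$ there is a quadric $Q$ of dimension $20r-2$ over a purely transcendental extension of $k$ such that $\CH^{10r-1}(Q)$ contains an element of order $2^{r-1}$.\qed
\end{theorem}

By \eqref{eq:rost} the same order occurs in every larger even dimension. Together with Proposition \ref{prop:easy}, this proves our main result.

\begin{theorem}\label{th:main}
Let $e(D)$ be the largest order of a torsion element of $\CH(Q)$, where $Q$ runs over the quadrics of dimension $D$ over the field extensions of $k$. If $D$ is odd, then $e(D)\leq2$. If $D$ is even, then
\[
2^{\lfloor (D+2)/20\rfloor-1}\leq e(D)\leq 2^{(D+2)/2}.
\]
\end{theorem}

In the middle codimension the torsion of the graded Grothendieck group is killed by $2$, by Theorem \ref{th:adams}. Hence:

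\begin{corollary}
Let $Q$ be the quadric of Theorem \ref{th:exponential}, with $r\geq2$. Then the kernel of $\varphi^{10r-1}$ contains an element of order $2^{r-2}$.\qed
\end{corollary}

\begin{example}
Explicit equations are available at the cost of a larger dimension. The $r^2$ pairs of coordinate characters form an intersecting family. Let $a_i,b_j,t_{ij}$ be independent variables over $k$ for $1\leq i,j\leq r$, except that $t_{11}=1$. Then the middle Chow group of the quadric
\[
\sum_{i,j=1}^r t_{ij}\big(x_{ij}^2-a_iy_{ij}^2-b_jz_{ij}^2+a_ib_jw_{ij}^2\big)=0
\]
over $k(a_i,b_j,t_{ij})$ contains an element of order $2^{r-1}$.
\end{example}

\section{Transfers of Pfister forms}\label{transfers}

We now construct torsion which survives in the graded Grothendieck group.

\subsection{The invariant \texorpdfstring{$\theta$}{theta}}
Let $Q\subset\Pp(V)$ be a quadric of even dimension $2d$. As before we write $\eta=1-[\cO_Q(-1)]$.

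\begin{dfn}
We define a homomorphism
\[
\theta\colon K_0(\overline Q)\to\Q,\qquad \theta(x)=\deg\big(\ch(x)\cdot\zeta\big),
\]
and use the same letter for its composite with $K_0(Q)\to K_0(\overline Q)$.
\end{dfn}

\begin{lemma}\label{lemm:theta}
\begin{enumerate}
\item The homomorphism $\theta$ vanishes on $1$ and on the multiples of $\eta$.
\item It vanishes on the class of any coherent sheaf supported on a smooth hyperplane section of $\overline Q$.
\item Let $X$ be a smooth projective geometrically connected variety, and $E\subset V\otimes\cO_X$ a totally isotropic subbundle of rank $d+1$. Let $p\colon\Pp(E)\to X$ and $f\colon\Pp(E)\to Q$ be the natural morphisms. Then for every $\xi\in K_0(X)$
\[
\theta(f_*p^*\xi)=\pm\deg\big(\ch(\xi)\cdot\td(E)\cdot\td(T_X)\big),
\]
with a sign independent of $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This follows from $d>0$ and $h\zeta=0$.

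(2) Let $Q'$ be the hyperplane section. Its dimension is odd, so $\CH(Q')_\Q$ injects into $\CH(\overline Q)_\Q$. Thus $h\zeta=0$ implies that $\zeta$ restricts to zero in $\CH(Q')_\Q$. The Chern character of the sheaf is a push-forward from $Q'$, and we conclude by the projection formula.

(3) The class $\td(T_Q)$ is a polynomial in $h$ with constant term $1$, so that $\td(T_Q)\cdot\zeta=\zeta$. By the Riemann--Roch theorem \cite[Theorem 15.2]{Fulton},
\[
\theta(f_*p^*\xi)=\deg\big(p^*\ch(\xi)\cdot p^*\td(T_X)\cdot\td(p^*E\otimes\cO(1))\cdot f^*\zeta\big).
\]
As $c_1(\cO(1))\cdot f^*\zeta=f^*(h\zeta)=0$, we may replace $p^*E\otimes\cO(1)$ with $p^*E$. The fibers of $p$ are mapped isomorphically onto $d$-dimensional linear subspaces, hence $p_*f^*\zeta=\pm[\overline X]$ by \eqref{eq:zeta}.
\end{proof}

\subsection{Weil restrictions of conics}
For a projective variety $X$, let $\ind_i(X)\subset\Z$ be the subgroup generated by the Euler characteristics of the coherent sheaves with support of dimension at most $i$. These are the Esnault--Levine--Wittenberg indices of \cite{Kollar}.

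Let $n\geq1$ and $L=k(\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n)$. The group $\Z/n\Z$ acts on $L$ by permuting the indices cyclically. Denote by $F$ the fixed field. Let $A_i$ be the quaternion algebra $(\alpha_i,\beta_i)$ over $L$, and set $A=A_1$. Let $X$ be the Weil restriction from $L$ to $F$ of the conic of $A$. Then $X_L=X_1\times\dots\times X_n$, where $X_i$ is the conic of $A_i$, and $\overline X\simeq(\Pp^1)^n$.

For a product of $n$ conics with independent Brauer classes, it is shown in \cite[\S 3]{Kollar} that $\ind_{n-1}\subset2\Z$. The Galois action improves this divisibility.

\begin{lemma}\label{lemm:index}
We have $\ind_n(X)=\Z$ and $\ind_{n-1}(X)\subset2^{v_2(n)+1}\Z$.
\end{lemma}
\begin{proof}
The first statement holds because $\chi(\cO_X)=1$. Let $\cF$ be a coherent sheaf on $X$ with support of dimension less than $n$. For $S\subset\{1,\dots,n\}$, let $\cO(-S)$ be the tensor product of the pull-backs to $\overline X$ of $\cO(-1)$ from the factors indexed by $S$, and set $\chi_S=\chi(\overline X,\cF\otimes\cO(-S))$. The element $\sum_S(-1)^{|S|}[\cO(-S)]$ is the class of a point, and $\cF$ has rank zero. Hence
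\begin{equation}\label{eq:chi}
\chi(\cF)=\chi_\varnothing=-\sum_{S\neq\varnothing}(-1)^{|S|}\chi_S.
\end{equation}

The tensor product $A_S$ of the algebras $A_i$ for $i\in S$ is a division algebra, being a product of generic quaternion algebras. It acts on the tensor product $\cI_S$ of the corresponding tautological bundles on $X_L$, and $\cI_S$ becomes $\cO(-S)^{\oplus2^{|S|}}$ over $\overline X$. The cohomology groups of $\cF\otimes\cI_S$ are $A_S$-modules, so their dimensions over $L$ are divisible by $4^{|S|}$. Thus $2^{|S|}$ divides $\chi_S$.

Since $\cF$ is defined over $F$, the integer $\chi_S$ depends only on the orbit of $S$ under $\Z/n\Z$. The stabilizer of a nonempty set $S$ acts freely on $S$, so its order divides $|S|$. The contribution of the orbit of $S$ to \eqref{eq:chi} therefore has valuation at least
\[
v_2(n)-v_2(|S|)+|S|\geq v_2(n)+1.\qedhere
\]
\end{proof}

\subsection{A family of transfers}
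We keep the above notation and fix $c\in L^\times$. Consider the $F$-vector space $V=A\oplus A$, of dimension $8n$, and the affine space $B$ over $F$ attached to $A\oplus L$. A point $(b,t)$ of $B$ defines a quadratic form on $V$ by
\[
q_{b,t}(x,y)=\Tr_{L/F}\big(c\Nrd(x)+\Trd(b\,\overline xy)+t\Nrd(y)\big),
\]
where $x\mapsto\overline x$ is the canonical involution. The form $q_{0,1}$ is nondegenerate, hence so is the generic form $q$ of the family, which is defined over $F'=F(B)$. Let $Q$ be its quadric. Its dimension is $2d$, where $d=4n-1$.

\begin{proposition}\label{prop:filtration}
For every $i$ we have $\theta\big(K_0(Q)_{(d+i)}\big)=\ind_i(X)$.
\end{proposition}
\begin{proof}
Let $Z'\subset\Pp(V)$ be the closed $F$-subscheme given by the equations $\overline xy=0$ and $\Nrd(y)=0$, and let $Z\subset Z'$ be given by the further equation $\Tr_{L/F}(c\Nrd(x))=0$. Let $\cQ\subset B\times\Pp(V)$ be the total space of the family of quadrics. At a point of $\Pp(V)-Z'$, the equation of $\cQ$ is a nonconstant affine function of $(b,t)$. So $\cQ$ is an affine bundle over $\Pp(V)-Z'$, while its part lying over $Z'$ is $B\times Z$. By \cite[Propositions 1.8 and 1.9]{Fulton}, the group $\CH(\cQ)$ is generated by the powers of the hyperplane class and by the classes $[B\times Y]$, where $Y$ is a subvariety of $Z$. This group maps onto $\CH(Q)$, which maps onto the graded Grothendieck group. Consequently $K_0(Q)_{(s)}$ is generated by powers of $\eta$ and by the image of $K_0'(Z)_{(s)}$, for every $s$. The powers of $\eta$ are killed by $\theta$, by Lemma \ref{lemm:theta}(1).

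Over an algebraic closure of $F'$, the space $V$ is the orthogonal sum of $n$ spaces of pairs $(x_e,y_e)$ of $2\times2$ matrices, for $e=1,\dots,n$. The conditions $y_e\neq0$ for all $e$ define an open $F$-subscheme $Z^\circ\subset Z$. Each subspace $y_e=0$ is proper and nondegenerate (as $c\neq0$), hence lies in a nondegenerate hyperplane. By Lemma \ref{lemm:theta}(2) and d\'evissage, $\theta$ vanishes on the classes of the sheaves supported on $Z-Z^\circ$.

Let $\cI\subset A\otimes_F\cO_X$ be the tautological right ideal, of rank $2n$, and $E=\cI\oplus\cI\subset V\otimes\cO_X$. The bundle $E$ has rank $d+1$ and the equations of $Z$ vanish on it, whence a proper morphism $f\colon\Pp(E)\to Z$. Every point $(x:y)$ of $Z^\circ$ with values in a field lifts to $\Pp(E)$ over the same field. Indeed each $y_e$ has rank one, so the right ideal generated by $y$ is a point of $X$. This ideal is the right annihilator of $\overline y$, and contains $x$ since $\overline yx=0$. Thus every subvariety of $Z$ meeting $Z^\circ$ is the birational image of a subvariety of $\Pp(E)$. By induction on $s$, the group $K_0'(Z)_{(s)}$ is generated by $f_*K_0(\Pp(E))_{(s)}$ and by classes of sheaves supported on $Z-Z^\circ$. We have shown that
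\[
\theta\big(K_0(Q)_{(d+i)}\big)=\theta\big(f_*K_0(\Pp(E))_{(d+i)}\big),
\]
where we still write $f_*$ for the induced homomorphism to $K_0(Q)$.

Let $p\colon\Pp(E)\to X$ be the projection. By the projective bundle theorem for Chow groups, $K_0(\Pp(E))_{(d+i)}$ is generated by $p^*K_0(X)_{(i)}$ and by multiples of $1-[\cO(-1)]$. The latter are killed by $\theta\circ f_*$, by the projection formula and Lemma \ref{lemm:theta}(1). Over $\overline X=(\Pp^1)^n$, the bundle $E$ is the sum of four copies of $\cO(-1)$ from each factor. If $\xi_e\in\CH^1(\overline X)$ is the pull-back of the class of a point of the $e$th factor, then $\xi_e^2=0$ and
\[
\td(E)=\prod_{e=1}^n(1-\xi_e/2)^4=\prod_{e=1}^n(1-2\xi_e)=\ch(\omega_X),
\]
where $\omega_X$ is the canonical bundle. Lemma \ref{lemm:theta}(3) gives $\theta(f_*p^*\xi)=\pm\chi(\xi\cdot[\omega_X])$ for $\xi\in K_0(X)$. The statement follows, since multiplication by $[\omega_X]$ is an automorphism of $K_0(X)_{(i)}$.
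\end{proof}

\begin{theorem}\label{th:sharp}
Let $n\geq1$, and let $Q$ be the above quadric of dimension $D=8n-2$. Set $j=D/2-n=3n-1$. Then each of the groups $\CH^j(Q)$ and $K_0(Q)^{(j/j+1)}$ contains an element of order $2^{v_2(n)+1}$.
\end{theorem}
\begin{proof}
We have $K_0(Q)^{(j)}=K_0(Q)_{(d+n)}$. By Proposition \ref{prop:filtration} and Lemma \ref{lemm:index} there are surjections
\[
\CH^j(Q)\xrightarrow{\ \varphi^j\ }K_0(Q)^{(j/j+1)}\xrightarrow{\ \theta\ }\Z/2^{v_2(n)+1}\Z.
\]
Their composite vanishes on $h^j$ by Lemma \ref{lemm:theta}(1). By \eqref{eq:low}, it maps some torsion element $z$ to a generator. The orders of $z$ and $\varphi^j(z)$ are then finite and divisible by $2^{v_2(n)+1}$.
\end{proof}

\begin{remark}
For a positive integer $n=D/2-j$, the bound of Theorem \ref{th:adams} is thus attained when $n$ is odd, and attained up to a factor $2$ when $n$ is even. We do not know whether this factor can be removed. When $n$ is a power of $2$ we obtain an element of order $(D+2)/4$, so the linear growth in Corollary \ref{cor:linear} cannot be improved.
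\end{remark}

\begin{corollary}\label{cor:four}
There is a quadric $Q'$ of dimension $12$ over a finitely generated extension of $k$ such that $\Tors\CH^4(Q')\simeq\Z/4\Z$.
\end{corollary}
\begin{proof}
Take $n=2$, and choose $c\in L^\times$ with $\Tr_{L/F}(c)=0$. Then $q(1,0)=0$, so $q$ is the orthogonal sum of a hyperbolic plane and of a form of dimension $14$. Let $Q'$ be the quadric of the latter. By Theorem \ref{th:sharp} and \eqref{eq:rost}, the group $\Tors\CH^4(Q')\simeq\Tors\CH^5(Q)$ contains an element of order $4$. On the other hand, by \cite{Kar96} the torsion subgroup of $\CH^4$ has at most four elements for every form of dimension greater than $8$.
\end{proof}

\begin{remark}
Completing the square shows that $q$ is the transfer of the form $\langle c,\,t-\Nrd(b)/c\rangle\otimes\Nrd$, which is similar to a $3$-fold Pfister form. The form of Corollary \ref{cor:four} therefore has the shape occurring in Rost's description \cite{Rost99} of the $14$-dimensional forms with trivial discriminant and trivial Clifford invariant. By \cite{Kar90, Kar91}, the codimension $4$ is the smallest one in which a quadric can carry a torsion cycle of order $4$.
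\end{remark}

\end{document}
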